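# Sharp decay and the stability threshold for 3D non-resistive MHD near a uniform field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study viscous, non-resistive, incompressible MHD on $\mathbb R^3$ near the field $e_3$. For every integer $N\ge3$, the equilibrium is stable in $H^N$ when the magnetic perturbation is small in a norm that is summable along $e_3$. No support or admissibility condition is needed. If summability is weakened to $p$-summability for any $p>1$, the equilibrium is unstable. In particular it is Lyapunov unstable in $H^N$. We also find the optimal decay rates. For admissible data we improve each of the four rates of Deng and Zhang by at least a factor $t^{-1/4}$. For non-admissible data we show that their rates fail, and we determine the correct ones.

## 1. Introduction

Write the magnetic field as $B=e_3+b$ and put $v=(u,b)$. The system is
$$
\partial_tu+u\cdot\nabla u-\Delta u+\nabla P=B\cdot\nabla b,\qquad
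\partial_tb+u\cdot\nabla b=B\cdot\nabla u,\qquad \operatorname{div}u=\operatorname{div}b=0, \tag{1.1}
$$
with $P=(-\Delta)^{-1}\partial_i\partial_j(u_iu_j-b_ib_j)$. All initial data are divergence free. We write $x=(x_h,x_3)$, and $\langle t\rangle=1+t$ for times.

Suppose $b_0$ is small and integrable in $x_3$. The field lines of $B_0$ are then the curves $\sigma\mapsto X_0(y_h,\sigma)$ with $\partial_\sigma X_0=B_0(X_0)$ and $X_0(y_h,\sigma)-(y_h,\sigma)\to0$ as $\sigma\to-\infty$ (see §4.1). Their total displacement is
$$
\mathcal S(y_h)=\int_{\mathbb R}b_0(X_0(y_h,\sigma))\,d\sigma .
$$
The condition $\mathcal S\equiv0$ is the *admissibility* condition of Lin, Xu and Zhang [LXZ].

### 1.1. Previous results

Xu and Zhang [XZ] proved global existence on $\mathbb R^3$ for small admissible data. Cai, Han and Zhao [CHZ] gave an energy proof for small $H^3$ data with $b_0$ admissible and supported in a slab.

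Abidi and Zhang [AZ] stated global existence without admissibility for $b_0=\delta\phi$, with $\phi\in C_c^3$ and $\delta$ small. Their velocity lies in $H^s$, $3/2<s\le3$, and is small in $\dot B^{1/2}_{2,1}$. Their argument rests on the bound $\nabla u\in L^1(\mathbb R_+;L^\infty)$.

The strongest decay statement I know of is the main theorem of Deng and Zhang [DZ]. It takes $b_0=\delta\phi$ with $\phi\in C_c^\infty$, and $u_0$ small in $W^{N_0,1}\cap H^{N_0}$ with $N_0$ large. Its rates appear in the table below.

In two dimensions, Ding, Pan and Zhu [DPZ] proved global existence for data small only in $H^2$. Norm inflation is known at low regularity [CNY] and near Couette flow [DKZ]. Those results do not address the stability of $(0,e_3)$ in $H^N(\mathbb R^3)$.

### 1.2. New results

Let $\Sigma_j=\mathbb R^2\times(j,j+1)$ and
$$
\|f\|_{\ell^pH^k}=\big\|(\|f\|_{H^k(\Sigma_j)})_{j\in\mathbb Z}\big\|_{\ell^p}.
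$$
Then $\ell^2H^k=H^k$ and $W^{k+2,1}\subset\ell^1H^k$. Throughout, $N\ge3$ is an integer and $0<\varepsilon\le\varepsilon_N$, where $\varepsilon_N$ is small. The constants $C$ in the theorems depend only on $N$.

**Theorem 1 (stability).** *If $\|u_0\|_{H^N}+\|b_0\|_{\ell^1H^N}\le\varepsilon$, then (1.1) has a unique global solution $v\in C([0,\infty);H^N)$, and*
$$
\sup_{t\ge0}\|v(t)\|_{H^N}^2+\int_0^\infty\|\nabla u\|_{H^N}^2\,dt\le C\varepsilon^2,\qquad \|v(t)\|_{L^\infty}\le C\varepsilon\langle t\rangle^{-1/2}.
$$

For the sharp rates, consider the upper bound
$$
\|v\|_{H^k}+\langle t\rangle^{\frac14}\|b\|_{W^{k-2,\infty}}+\langle t\rangle^{\frac12}\|\nabla u\|_{H^{k-1}}+\langle t\rangle^{\frac34}\|u\|_{W^{k-2,\infty}}\le C\varepsilon\langle t\rangle^{-a} \tag{1.2}
$$
and the matching lower bounds, as $t\to\infty$,
$$
\begin{aligned}
&\liminf t^{a}\|b\|_{L^2}>0, &&\liminf t^{a+\frac14}\|b\|_{L^\infty}>0,\\
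&\limsup t^{a+\frac12}\|\nabla u\|_{L^2}>0, &&\limsup t^{a+\frac34}\|u\|_{L^\infty}>0 .
\end{aligned} \tag{1.3}
$$

**Theorem 2 (sharp decay).**

**(a)** *If $\|v_0\|_{\ell^1H^N}\le\varepsilon$, then (1.2) holds with $a=\frac14$ and $k=N-1$. For every such datum with $\mathcal S\not\equiv0$, (1.3) holds with $a=\frac14$, and $\int_0^\infty\|\nabla u\|_{L^\infty}dt=\infty$.*

**(b)** *Let $N\ge4$, $\mathcal S\equiv0$ and*
$$\|u_0\|_{L^1}+\|u_0\|_{\ell^1H^N}+\|(1+x_3^2)^{1/2}b_0\|_{\ell^1H^N}\le\varepsilon .$$
*Then (1.2) holds with $a=\frac34$ and $k=N-2$. These rates are optimal in this class: (1.3) holds with $a=\frac34$ when $b_0=0$ and $u_0=\delta\varphi$, where $\varphi\in C_c^\infty$, $\int\varphi\,dx_3\not\equiv0$ and $\delta>0$ is small.*

**Theorem 3 (instability).** *Let $1<p\le2$ and $\eta,R>0$. There is $b_0\in C_c^\infty$ with $\|b_0\|_{\ell^pH^N}<\eta$ such that the solution with data $(0,b_0)$ satisfies $\|v(T)\|_{H^N}>R$ at some time $T$ in its interval of existence.*

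Thus, for $1\le p\le2$, data small in $\ell^pH^N$ stay small in $H^N$ if and only if $p=1$. Theorem 3 does not assert blow-up.

### 1.3. Comparison

Theorem 1 removes both admissibility and the support condition from the existence theorem of [CHZ]. It does not cover the rough velocities allowed in [AZ].

With $N=6$, Theorem 2 covers all the data of [DZ]. The decay exponents are:

| | $\Vert(u,b)\Vert_{H^2}$ | $\Vert\nabla u\Vert_{L^2}$ | $\Vert b\Vert_{W^{2,\infty}}$ | $\Vert u\Vert_{W^{2,\infty}}$ |
|---|---|---|---|---|
| stated in [DZ], with $\kappa>0$ | $1/2$ | $1$ | $3/4-\kappa$ | $5/4-\kappa$ |
| $\mathcal S\equiv0$ (optimal) | $3/4$ | $5/4$ | $1$ | $3/2$ |
| $\mathcal S\not\equiv0$ (exact for each datum) | $1/4$ | $3/4$ | $1/2$ | $1$ |

The last row corrects the literature; I refer here to the arXiv versions of [AZ] and [DZ]. For $b_0=\delta\phi$ one has $\mathcal S=\delta\int\phi\,dx_3+O(\delta^2)$, which is in general nonzero. The field (7.1) below is an explicit example. For such data the rates of [DZ] are false, and so is the $L^1_tL^\infty_x$ bound used in [AZ]. The discrepancy arises in [DZ, §2.1]. There the corrector $\widetilde Y$ contains a vertical cutoff, and the identity for $\partial_3\widetilde Y$ omits the derivative of this cutoff multiplied by $\mathcal S$.

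The field-aligned Lagrangian coordinates and the linear propagator come from [LXZ, XZ, AZ, DZ], but no theorem of those papers is used. The main new tool is a Sobolev norm in the variables $(y_h,y_3/\sqrt{1+t})$. It keeps the deformation small even though $\|\nabla u\|_{L^\infty}$ is not integrable in time.

Theorem 3 combines magnetic relaxation with frozen field lines, as in Moffatt [Mo], with a short-wave perturbation, as in [FV]. Using a large Lagrangian deformation to amplify such a perturbation is the strategy of Bourgain and Li [BL].

### 1.4. Standard facts

For $v_0\in H^N$ there is a unique maximal solution $v\in C([0,T^*);H^N)$, with $\nabla u\in L^2_{\rm loc}([0,T^*);H^N)$. If $T^*<\infty$, then $\|v\|_{H^N}$ is unbounded. Higher Sobolev regularity persists on $[0,T^*)$. See [FMRR]; the background field only adds a skew-symmetric term. The energy identity is
$$
\|v(t)\|_{L^2}^2+2\int_0^t\|\nabla u\|_{L^2}^2\,d\tau=\|v_0\|_{L^2}^2. \tag{1.4}
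$$
We freely use the Sobolev, Gagliardo–Nirenberg and Moser inequalities. In §§2–5, implicit constants depend only on $N$.

## 2. Norms

Put $m=N-1\ge2$. Tile each slab by unit cubes $Q$ and set
$$
\|f\|_{\mathcal H^r(\Sigma_j)}=\Big(\sum_{Q\subset\Sigma_j}\|f\|_{H^r(Q)}^4\Big)^{1/4}.
$$
These auxiliary norms let us avoid any localization of $u_0$ in Theorem 1. For $0\le r\le m$, the space $H^m(Q)$ multiplies $H^r(Q)$. Hence, on each slab,
$$
\|f\|_{L^\infty}\lesssim\|f\|_{\mathcal H^m}\le\|f\|_{H^m},\qquad
\|fg\|_{H^m}\lesssim\|f\|_{\mathcal H^m}\|g\|_{\mathcal H^m},\qquad
\|fg\|_{H^r}\lesssim\|f\|_{\mathcal H^m}\|g\|_{H^r}. \tag{2.1}
$$
Moreover,
$$
\|f\|_{\ell^2\mathcal H^r}\lesssim\big\|\min(1,|\xi_h|)^{1/2}\langle\xi\rangle^r\hat f\big\|_{L^2},\qquad \langle\xi\rangle=(1+|\xi|^2)^{1/2}. \tag{2.2}
$$
It suffices to check this for $r=0$. For the part with $|\xi_h|\ge1$, use $\|f\|_{\ell^2\mathcal H^0}\le\|f\|_{L^2}$. For the rest, use $\|f\|_{\ell^2\mathcal H^0}\le\|f\|_{L^2_{x_3}L^4_{x_h}}$ and $\dot H^{1/2}(\mathbb R^2)\subset L^4$.

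**Lemma 2.1.** *Let $\Phi=\mathrm{id}+Z$ be $C^1$, with $\|\nabla Z\|_{\ell^\infty\mathcal H^m}$ small. Then $\|f\circ\Phi\|_{H^r}\simeq\|f\|_{H^r}$ for $f\in H^r$ and $0\le r\le N$. If also $|Z|\le1$, the same holds in $\ell^1H^r$, with or without the weight $1+|j|$ on $\Sigma_j$.*

*Proof.* The map $\Phi$ is bi-Lipschitz, so the case $r=0$ is a change of variables. If $|Z|\le1$, the image of a slab meets at most three slabs. By (2.1), $\nabla(f\circ\Phi)=((\nabla f)\circ\Phi)(I+\nabla Z)$ has $H^r(\Sigma_j)$ norm comparable to that of $(\nabla f)\circ\Phi$ for $r\le m$. Now induct on $r$. ∎

Define $\mathcal R_tf(y)=f(y_h,\langle t\rangle^{1/2}y_3)$ and
$$
\|f\|_{k,t}=\langle t\rangle^{1/4}\|\mathcal R_tf\|_{H^k}\simeq\|w_t^k\hat f\|_{L^2},\qquad [f]_t=\|\mathcal R_tf\|_{\ell^\infty\mathcal H^m},
$$
where
$$
w_t^2=\langle\xi\rangle^2+t\xi_3^2=\langle\xi\rangle^2(1+t\mu),\qquad \mu=\xi_3^2/\langle\xi\rangle^2 .
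$$
Note that $\|f\|_{H^k}\le\|f\|_{k,t}$. We use the same letter for a symbol and its Fourier multiplier. Let $\omega=\min(1,|\xi|)^{1/2}$, so that $|\xi|\le\omega w_t$.

Applying (2.1), (2.2) and Sobolev's inequality to $\mathcal R_tf$ and $\mathcal R_tg$ gives, for $0\le r\le m$ and $k\ge2$,
$$
\|f\|_{L^\infty}\lesssim[f]_t\lesssim\langle t\rangle^{-1/4}\|\omega f\|_{m,t},\qquad [fg]_t\lesssim[f]_t[g]_t, \tag{2.3}
$$
$$
\|fg\|_{m,t}\lesssim[f]_t\|\omega g\|_{m,t},\qquad \|fg\|_{r,t}\lesssim[f]_t\|g\|_{r,t}, \tag{2.4}
$$
$$
\|f\|_{L^6}\lesssim\langle t\rangle^{-\frac16}\|f\|_{1,t},\quad
\|f\|_{W^{k-2,\infty}}\lesssim\langle t\rangle^{-\frac14}\|f\|_{k,t},\quad
\|fg\|_{k,t}\lesssim\langle t\rangle^{-\frac14}\|f\|_{k,t}\|g\|_{k,t}. \tag{2.5}
$$

**Lemma 2.2.** *For fixed $c>0$,*
$$
\|e^{-ct\mu}f\|_{k,t}\lesssim\min\Big\{\|f\|_{H^k},\ \langle t\rangle^{-1/4}\|f\|_{\ell^1H^k}^{1/2}\|f\|_{\ell^1H^{k+1}}^{1/2}\Big\}.
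$$

*Proof.* We have $w_t^ke^{-ct\mu}\lesssim\langle\xi\rangle^ke^{-ct\mu/2}$, which gives the first bound. Where $|\xi_3|\ge\langle\xi_h\rangle$ we have $\mu\ge\frac12$, so this region decays exponentially. Elsewhere $\langle\xi\rangle\simeq\langle\xi_h\rangle$, and
$$\int_{|\xi_3|\le\langle\xi_h\rangle}e^{-ct\mu}\,d\xi_3\lesssim\langle t\rangle^{-1/2}\langle\xi_h\rangle .$$
Minkowski's inequality gives $\|\langle\xi_h\rangle^r\sup_{\xi_3}|\hat f|\,\|_{L^2_{\xi_h}}\lesssim\|f\|_{\ell^1H^r}$. Use this for $r=k$ and $r=k+1$, and apply Cauchy–Schwarz. ∎

Finally, put $t^-=\max(0,\frac{t-1}2)$, $J_t=[t^-,t]$ and
$$\|f\|_{k,J_t}^2=\int_{J_t}\|f(\tau)\|_{k,\tau}^2\,d\tau .$$
We have $\langle\tau\rangle\simeq\langle t\rangle$ on $J_t$. By *dyadic summation* we mean the following fact. If $h\ge0$, $\gamma\neq0$ and $\int_{J_t}h\le M\langle t\rangle^\gamma$ for all $t\le T$, then $\int_0^th\lesssim_\gamma M\langle t\rangle^{\max(\gamma,0)}$ for $t\le T$.

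## 3. Linear estimates

Consider
$$
\partial_tV_1=\Delta V_1+\partial_3V_2+f,\qquad \partial_tV_2=\partial_3V_1 . \tag{3.1}
$$
Let $\Gamma(t,\xi)$ solve $\Gamma''+|\xi|^2\Gamma'+\xi_3^2\Gamma=0$ with $\Gamma(0)=0$ and $\Gamma'(0)=1$. The propagator of (3.1) is
$$
\mathbb U(t)=\begin{pmatrix}\Gamma'&i\xi_3\Gamma\\ i\xi_3\Gamma&\Gamma'+|\xi|^2\Gamma\end{pmatrix}.
$$
Put $K=|\Gamma'|+|\xi_3\Gamma|$ and $\nu=\xi_3^2/|\xi|^2$. Let $\mathbf 1_s$ be the indicator of $\{|\xi_3|<|\xi|^2/4\}$; on this set $\nu<|\xi|^2/16$. For some $c>0$,
$$
\begin{aligned}
|\xi|^2|\Gamma|&\lesssim e^{-ct|\xi|^2}+\mathbf 1_s\,e^{-ct\nu},\\
K&\lesssim e^{-ct|\xi|^2}+\mathbf 1_s\,|\xi|^{-1}\nu^{1/2}e^{-ct\nu},\\
|\Gamma'|&\lesssim e^{-ct|\xi|^2}+\mathbf 1_s\,|\xi|^{-2}\nu\, e^{-ct\nu}.
\end{aligned} \tag{3.2}
$$
To see this, let $\lambda_\pm$ be the characteristic roots, ordered so that $|\lambda_+|\le|\xi_3|\le|\lambda_-|$. Then
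$$\Gamma=\frac{e^{t\lambda_+}-e^{t\lambda_-}}{\lambda_+-\lambda_-},\qquad \Gamma'=e^{t\lambda_-}+\lambda_+\Gamma .$$
The bounds (3.2) follow in each of three regions.

- If $|\xi_3|<|\xi|^2/4$, then $-2\nu\le\lambda_+\le-\nu$, $\lambda_-\le-|\xi|^2/2$ and $\lambda_+-\lambda_-\ge|\xi|^2/2$.
- If $|\xi|^2/4\le|\xi_3|\le|\xi|^2$, then $\operatorname{Re}\lambda_\pm\le-|\xi|^2/16$, so $|\Gamma|\le te^{-t|\xi|^2/16}$.
- If $|\xi_3|\ge|\xi|^2$, then $\operatorname{Re}\lambda_\pm=-|\xi|^2/2$ and $|\lambda_+-\lambda_-|\ge|\xi_3|$.

Since $\mu\le\min(|\xi|^2,\nu)$, the bounds (3.2) remain true, with a smaller $c$, after the left sides are multiplied by $e^{c_0t\mu}$ for a small $c_0>0$. A tilde will denote multiplication by this factor. Uniformly in $\xi$, we obtain
$$
\widetilde K+|\xi|^2|\widetilde\Gamma|\lesssim1,\qquad |\xi|\widetilde K\lesssim t^{-1/2},\qquad
\int_0^\infty|\xi|^2\big(\widetilde K^2+|\widetilde{\Gamma'}|\big)\,dt\lesssim1 . \tag{3.3}
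$$
In particular $|\mathbb U(t)|\lesssim e^{-c_0t\mu}$. Polar coordinates and the bound $\int_{\mathbb S^2}\nu^je^{-ct\nu}\lesssim t^{-j-1/2}$, for $j=0,1$, give
$$
\|\langle\xi\rangle^{-1}\widetilde K\|_{L^2_\xi}\lesssim t^{-3/4},\qquad \||\xi|\Gamma\|_{L^2(|\xi|\le1)}\lesssim t^{-1/4}. \tag{3.4}
$$

**Lemma 3.1.** *Suppose $V=(V_1,V_2)$ solves (3.1) and $|\hat f|\lesssim|\xi||\hat G|$. Then, for some $c>0$,*
$$
\|V(t)-\mathbb U(t)V(0)\|_{k,t}\lesssim\langle t\rangle^{-1/2}\int_0^{t^-}\|e^{-ct\mu}G(\tau)\|_{k,t}\,d\tau+\|G\|_{k,J_t}, \tag{3.5}
$$
$$
\|\nabla V_1\|_{k,J_t}\lesssim\|V(t^-)\|_{k,t^-}+\|G\|_{k,J_t}. \tag{3.6}
$$

*Proof.* We use $w_t^k\lesssim e^{c_0(t-\tau)\mu}w_\tau^k$ for $\tau\le t$.

The Duhamel integrand is bounded by $|\xi|K(t-\tau)|\hat G(\tau)|$. For $0<\tau<t^-$ we have $t-\tau\ge\langle t\rangle/2$, and we use the second bound in (3.3). On $J_t$ we use Cauchy–Schwarz in $\tau$ and the third bound. This proves (3.5).

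For $s\in J_t$,
$$
|\xi||\hat V_1(s)|\lesssim|\xi|K(s-t^-)|\hat V(t^-)|+\int_{t^-}^s|\xi|^2|\Gamma'(s-\tau)||\hat G(\tau)|\,d\tau .
$$
Multiply by $w_s^k$ and take the $L^2_s$ norm at fixed $\xi$. Young's inequality and (3.3) then give (3.6). ∎

## 4. Proof of Theorem 1

### 4.1. Lagrangian coordinates

We first solve
$$
Y_0(y)=\int_{-\infty}^{y_3}b_0\big((y_h,\sigma)+Y_0(y_h,\sigma)\big)\,d\sigma .
$$
The operator $\int_{-\infty}^{y_3}$ is bounded from $\ell^1H^N$ to $\ell^\infty H^N$. By Lemma 2.1, the right side therefore preserves a ball of radius $C\varepsilon$ in $\ell^\infty H^N$. This ball is complete in the sup norm. The map is a contraction in that norm, because $\sum_j\|\nabla b_0\|_{L^\infty(\Sigma_j)}\lesssim\varepsilon$.

The fixed point gives a $C^1$ diffeomorphism $X_0=\mathrm{id}+Y_0$ with
$$
\partial_3X_0=B_0\circ X_0,\qquad \sup_{y_3}\|\nabla Y_0(\cdot,y_3)\|_{H^m(\mathbb R^2)}\lesssim\|\partial_3Y_0\|_{\ell^1H^N}\lesssim\varepsilon . \tag{4.1}
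$$
As $y_3\to-\infty$ we have $\nabla Y_0\to0$, so Liouville's formula gives $\det\nabla X_0=1$. As $y_3\to+\infty$ we have $Y_0(\cdot,y_3)\to\mathcal S$ in $H^N(\mathbb R^2)$.

Let $X=\mathrm{id}+Y$ solve $\partial_tX=u(t,X)$ with $X(0)=X_0$. Then $\det\nabla X=1$. Also $\partial_3X=B\circ X$, since both sides solve the same linear ODE in $t$ with the same initial value. Hence
$$
V=(V_1,V_2):=(\partial_tY,\partial_3Y)=v\circ X .
$$
By the usual regularity of flows of $H^N$ fields, $V$ is locally bounded in $H^N$ and continuous in $H^m$ on $[0,T^*)$.

The matrix $A=(\nabla X)^{-1}$ is the adjugate of $\nabla X$. Thus $A-I$ is a polynomial in $\nabla Y$ without constant term. Piola's identity gives $(\partial_if)\circ X=\partial_j(A_{ji}\,f\circ X)$. With $q=P\circ X$, it follows that $V$ solves (3.1) with
$$
f=\operatorname{div}F-\nabla q,\qquad F_{ij}=(AA^\top-I)_{jl}\,\partial_l(V_1)_i-(A-I)_{ji}\,q . \tag{4.2}
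$$

### 4.2. The bootstrap

For $T<T^*$ define
$$
M=M(T)=\sup_{t\le T}\ \langle t\rangle^{1/4}\big(\|\omega V(t)\|_{m,t}+\|\omega\nabla V_1\|_{m,J_t}\big).
$$
This is continuous in $T$, and $M(0)\lesssim\varepsilon$. Assume that $M$ is below a small fixed constant, and let $t\le T$.

**Step 1: the deformation stays small.** We claim that
$$
[\nabla Y]_t\lesssim\varepsilon+M,\qquad [V]_t\lesssim M\langle t\rangle^{-1/2}. \tag{4.3}
$$
The second bound follows from (2.3). For the first, we estimate $\partial^\alpha\mathcal R_t\nabla Y$ in $\ell^\infty\mathcal H^0$ for each $|\alpha|\le m$.

If $\alpha_3\ge1$, its $L^2$ norm is at most
$$\langle t\rangle^{1/4}\|\nabla V_2\|_{m-1,t}\lesssim\langle t\rangle^{1/4}\|\omega V_2\|_{m,t}\le M .$$
If $\alpha_3=0$, write $\nabla Y=\nabla Y_0+\int_0^t\nabla V_1\,d\tau$. The first term contributes $O(\varepsilon)$ by (4.1). By (2.2) and dyadic summation, the second contributes at most
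$$
C\langle t\rangle^{-1/4}\int_0^t\|\omega\nabla V_1\|_{H^m}\,d\tau\lesssim M .
$$

**Step 2: Eulerian and Lagrangian norms agree.** Let $E=\operatorname{diag}(1,1,\langle t\rangle^{1/2})$ and $\Phi=E^{-1}\circ X\circ E$. Then
$$\mathcal R_t(f\circ X)=(\mathcal R_tf)\circ\Phi,\qquad \nabla\Phi-I=E^{-1}(\mathcal R_t\nabla Y)E .$$
The only entries enlarged by the conjugation are components of $\langle t\rangle^{1/2}\mathcal R_tV_2$, and (4.3) controls them. Lemma 2.1 and (2.4) therefore give
$$
\|f\circ X\|_{r,t}\simeq\|f\|_{r,t},\qquad\|\nabla(f\circ X)\|_{r,t}\simeq\|\nabla f\|_{r,t}\qquad(0\le r\le m). \tag{4.4}
$$

**Step 3: the nonlinear terms.** Riesz transforms are bounded in $\|\cdot\|_{r,t}$, uniformly in $t$. Using (4.4) twice,
$$
\|q\|_{r,t}\lesssim\|v\otimes v\|_{r,t}\lesssim\|V\otimes V\|_{r,t}\qquad(0\le r\le m). \tag{4.5}
$$
By (2.3), (2.4) and (4.3),
$$
\|q\|_{m,t}\lesssim M^2\langle t\rangle^{-3/4},\qquad \|F\|_{m,t}\lesssim(\varepsilon+M)\big(\|\omega\nabla V_1\|_{m,t}+\|q\|_{m,t}\big).
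$$
So $G=F-qI$ satisfies
$$
\|G\|_{m,J_t}\lesssim(\varepsilon+M)M\langle t\rangle^{-1/4},\qquad \int_0^t\|G\|_{H^m}\,d\tau\lesssim(\varepsilon+M)M\langle t\rangle^{1/4}. \tag{4.6}
$$
Then (3.5) and the first bound of Lemma 2.2 give
$$
\|V(t)-\mathbb U(t)V(0)\|_{m,t}\lesssim(\varepsilon+M)M\langle t\rangle^{-1/4}. \tag{4.7}
$$

**Step 4: closing the estimate.** By (3.3), $\omega\widetilde K\lesssim\langle t\rangle^{-1/4}$. Use this for the first column of $\mathbb U$, and Lemma 2.2 for the second:
$$
\|\omega\,\mathbb U(t)V(0)\|_{m,t}\lesssim\langle t\rangle^{-1/4}\big(\|V_1(0)\|_{H^m}+\|V_2(0)\|_{\ell^1H^N}\big)\lesssim\varepsilon\langle t\rangle^{-1/4}.
$$
Combine this with (4.6), (4.7), and (3.6) applied to $\omega V$. We get $M\lesssim\varepsilon+(\varepsilon+M)M$. By continuity, $M\lesssim\varepsilon$ on $[0,T^*)$.

In particular, (4.3) gives $\|v\|_{L^\infty}\lesssim\varepsilon\langle t\rangle^{-1/2}$. Also $(\nabla u)\circ X=\nabla V_1+\nabla V_1(A-I)$. So (4.4), (2.4) and $|\xi|\le\omega w_t$ yield
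$$
\|\nabla v\|_{m-1,t}+\|\nabla^2u\|_{m-1,J_t}\lesssim\varepsilon\langle t\rangle^{-1/4}. \tag{4.8}
$$

### 4.3. The top derivative

The plain $H^N$ estimate contains $\|\nabla u\|_{L^\infty}\|\nabla^Nb\|_{L^2}^2$, whose coefficient need not be integrable in time. We remove this term by pulling tensors back with the flow.

Let $D_t=\partial_t+u\cdot\nabla$ and $\mathsf F=\nabla X\circ X^{-1}$, so that $D_t\mathsf F=(\nabla u)\mathsf F$. For a vector-valued $N$-linear map $\mathsf T$, set
$$
\mathcal G\mathsf T=\mathsf F^{-1}\mathsf T(\mathsf F\cdot,\dots,\mathsf F\cdot),\qquad
\mathcal C\mathsf T=-(\nabla u)\mathsf T+\sum_{r=1}^N\mathsf T(\cdot,\dots,(\nabla u)\cdot,\dots,\cdot),
$$
with $\nabla u$ in the $r$-th slot. Then $D_t(\mathcal G\mathsf T)=\mathcal G(D_t+\mathcal C)\mathsf T$.

The operator $\mathcal G$ is a polynomial in $\nabla Y\circ X^{-1}$, and $\|\mathcal G-\mathrm{Id}\|_{L^\infty}\lesssim\varepsilon$. Since $B\cdot\nabla$ corresponds to $\partial_{y_3}$, (2.5) gives
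$$
\|B\cdot\nabla\mathcal G\|_{L^6}+\|\nabla v\|_{L^6}\lesssim\|\nabla V\|_{L^6}\lesssim\varepsilon\langle t\rangle^{-5/12}. \tag{4.9}
$$
By (4.3), $\mathcal R_t\nabla^2Y$ is $O(\varepsilon)$ in $H^1$ on each unit cube. By the trace theorem, $\nabla^2Y$ is then $O(\varepsilon)$ in $L^4$ on each horizontal unit square, and hence on each unit cube. Therefore
$$
\|\,|\nabla\mathcal G|\,f\|_{L^2}\lesssim\varepsilon\|f\|_{H^1}. \tag{4.10}
$$

Leibniz's rule gives
$$
(D_t+\mathcal C)\nabla^Nb=B\cdot\nabla\nabla^Nu+\sum_{j=2}^N\nabla^ju*\nabla^{N+1-j}b,
$$
where $*$ denotes a bilinear contraction. No term with $j=1$ remains on the right. Thus $\alpha=\mathcal G\nabla^Nu$ and $\beta=\mathcal G\nabla^Nb$ satisfy
$$
D_t\alpha=\mathcal G\Delta\nabla^Nu+B\cdot\nabla\beta+r_1,\qquad D_t\beta=B\cdot\nabla\alpha+r_2,
$$
where
$$
r_2=-(B\cdot\nabla\mathcal G)\nabla^Nu+\mathcal G\sum_{j=2}^N\nabla^ju*\nabla^{N+1-j}b .
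$$
Up to bounded coefficients, $r_1$ consists of $(B\cdot\nabla\mathcal G)\nabla^Nb$, products $\nabla^jv*\nabla^{N+1-j}v$ with $1\le j\le N$, and double Riesz transforms of such products. The last come from $\Delta P=\partial_ib_j\partial_jb_i-\partial_iu_j\partial_ju_i$.

Fix $T<T^*$ and put
$$
W^2=\sup_{t\le T}\|v\|_{H^N}^2+\int_0^T\|\nabla u\|_{H^N}^2\,dt,\qquad h(t)=\|\nabla^2u\|_{m-1,t}.
$$
Gagliardo–Nirenberg gives $\|\nabla^jv*\nabla^{N+1-j}v\|_{L^{3/2}}\lesssim\|\nabla v\|_{L^6}\|\nabla^Nv\|_{L^2}$. Hence, by (4.9),
$$\|r_1\|_{L^{3/2}}\lesssim\varepsilon\langle t\rangle^{-5/12}W .$$
In $r_2$, put $\nabla^Nu$ in $L^3$ and its coefficient in $L^6$. For $2\le j\le N-1$, use (2.5) and (4.8) in the form
$$
\|\nabla^ju\|_{L^6}\lesssim\langle t\rangle^{-1/6}h,\qquad \|\nabla^{N+1-j}b\|_{L^3}\lesssim(\varepsilon\langle t\rangle^{-1/4}W)^{1/2}.
$$
Since $\|\nabla^Nu\|_{L^3}\lesssim h^{1/2}\|\nabla u\|_{H^N}^{1/2}$, we obtain
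$$
\int\big(|r_1||\alpha|+|r_2||\beta|\big)dx\lesssim\varepsilon\langle t\rangle^{-5/12}h^{1/2}\|\nabla u\|_{H^N}^{1/2}W+\varepsilon^{1/2}\langle t\rangle^{-7/24}h\,W^{3/2}.
$$
By (4.8), $\|h\|_{L^2(J_t)}\lesssim\varepsilon\langle t\rangle^{-1/4}$. By Hölder's inequality, the integral of each term over $J_t$ is $O(\varepsilon^{3/2}W^{3/2}\langle t\rangle^{-1/24})$. This is dyadically summable.

Now take the $L^2$ energy identity for $(\alpha,\beta)$. It is legitimate because $u$ is Lipschitz, $\alpha\in L^2_tH^1$, $\partial_t\alpha\in L^2_tH^{-1}$ and $D_t\beta\in L^2_tL^2$. The terms containing $B\cdot\nabla$ cancel. By (4.10), the viscous term is at most $-c\|\nabla^{N+1}u\|_{L^2}^2+C\varepsilon\|\nabla u\|_{H^N}^2$. Adding (1.4), we find
$$
W^2\lesssim\varepsilon^2+\varepsilon W^2+\varepsilon^{3/2}W^{3/2}.
$$
Thus $W\lesssim\varepsilon$ uniformly in $T$, and so $T^*=\infty$. This proves Theorem 1. ∎

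## 5. The upper bounds in Theorem 2

### 5.1. Reduction to one estimate

**Lemma 5.1.** *Let $k\ge2$ and $a\in\{\frac14,\frac34\}$. If $\|v(t)\|_{k,t}\lesssim\varepsilon\langle t\rangle^{-a}$ for all $t$, then (1.2) holds.*

*Proof.* The first two terms of (1.2) are controlled by the hypothesis and (2.5). For the other two, put
$$
\mathcal N_t(f)=\|\langle\xi\rangle^{k-2}\hat f\|_{L^1}+\langle t\rangle^{-1/4}\|\nabla f\|_{H^{k-1}},\qquad n(t)=\mathcal N_t(u(t)).
$$
We must show that $n(t)\lesssim\varepsilon\langle t\rangle^{-a-3/4}$. Since $n\lesssim\|u\|_{H^k}$, we may assume $t\ge2$. Duhamel's formula for (1.1), started at $t/2$, gives
$$
|\hat u(t)|\lesssim K(\tfrac t2)|\hat v(\tfrac t2)|+\int_{t/2}^t|\xi|K(t-\tau)|\widehat{u\otimes b}|\,d\tau+\int_{t/2}^t|\xi||\Gamma'(t-\tau)||\widehat{v\otimes v}|\,d\tau .
$$

*First term.* By (3.3) and (3.4), $\mathcal N_t(K(\sigma)f)\lesssim\sigma^{-3/4}\|f\|_{H^{k-1}}$ for $0<\sigma\le t$. So this term contributes $O(\varepsilon t^{-a-3/4})$.

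*Second term.* By Moser's inequality and (2.5),
$$
\|u\otimes b\|_{H^k}\lesssim\|u\|_{L^\infty}\|b\|_{H^k}+\|b\|_{L^\infty}\|\nabla^ku\|_{L^2}\lesssim n(\tau)\|b\|_{k,\tau}\lesssim\varepsilon t^{-1/4}n(\tau).
$$
Integrating against $(t-\tau)^{-3/4}$ gives a contribution $O(\varepsilon\sup_{[t/2,t]}n)$.

*Third term.* Let $\varpi=\min(1,|\xi|)^{3/4}$. Integrating first in $\xi_3$ gives $\int\varpi^{-2}\langle\xi\rangle^{-2}w_t^{-2}d\xi\lesssim t^{-1/2}$. Together with $|\xi|\le\varpi w_t$, this yields
$$
\mathcal N_t(f)\lesssim t^{-1/4}\|\varpi\langle\xi\rangle^{k-1}w_t\hat f\|_{L^2}. \tag{5.1}
$$
Next, for $\tau\in[t/2,t]$,
$$
\|\varpi^{-1}w_t^k\,\widehat{v\otimes v}(\tau)\|_{L^2}\lesssim t^{-1/4}\|v(\tau)\|_{k,\tau}^2 . \tag{5.2}
$$
On $|\xi|\ge1$ this is (2.5). On $|\xi|\le1$ it follows from the local integrability of $|\xi_h|^{-3/2}$ on $\mathbb R^2$ and from Young's inequality:
$$
\|w_t^k\,\widehat{v\otimes v}\|_{L^\infty_{\xi_h}L^2_{\xi_3}}\lesssim\|w_t^k\hat v\|_{L^2}\|\hat v\|_{L^2_{\xi_h}L^1_{\xi_3}}\lesssim t^{-1/4}\|v\|_{k,t}^2 .
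$$
Finally, $\varpi^2\langle\xi\rangle|\xi|^{-1}\lesssim|\xi|^{1/2}$ and $w_t^{-1}\le w_t^{-1/2}\le(t\nu)^{-1/4}|\xi|^{-1/2}$. Use these on the second part of the bound for $\Gamma'$ in (3.2), and $\langle\xi\rangle\le w_t$ on the first part. This gives
$$
\varpi^2\langle\xi\rangle w_t^{-1}|\xi||\Gamma'(\sigma)|\lesssim\min(\sigma^{-1/2},\sigma^{-5/4})+t^{-1/4}\sigma^{-3/4}.
$$
The right side has bounded integral over $(0,t/2)$. By (5.1) and (5.2), the third term contributes $O(\varepsilon^2t^{-2a-1/2})$. Since $a\ge\frac14$, this is $O(\varepsilon^2t^{-a-3/4})$.

Altogether $n(t)\lesssim\varepsilon t^{-a-3/4}+\varepsilon\sup_{[t/2,t]}n$. Multiply by $t^{a+3/4}$, take the supremum over a bounded time interval, and absorb the last term. ∎

### 5.2. Case (a)

Here $\|V(0)\|_{\ell^1H^N}\lesssim\varepsilon$ by Lemma 2.1. So Lemma 2.2 gives $\|\mathbb U(t)V(0)\|_{m,t}\lesssim\varepsilon\langle t\rangle^{-1/4}$. By Step 3 of §4.2, (3.6) and dyadic summation,
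$$
\|V\|_{m,t}+\|(\nabla V_1,q)\|_{m,J_t}\lesssim\varepsilon\langle t\rangle^{-1/4},\qquad\|\nabla(Y(t)-Y_0)\|_{H^m}\lesssim\varepsilon\langle t\rangle^{1/4}. \tag{5.3}
$$
Now (4.4) and Lemma 5.1 give (1.2) with $a=\frac14$ and $k=m$.

### 5.3. Case (b)

Let $k=N-2=m-1$. Since $\mathcal S=0$, we can recover $Y_0$ by integrating $\partial_3Y_0$ from either end of the $y_3$ axis. Hence
$$
\|Y_0\|_{\ell^1H^N}\lesssim\sum_j(1+|j|)\|\partial_3Y_0\|_{H^N(\Sigma_j)}\lesssim\varepsilon .
$$
With (5.3), this gives $\|\nabla Y\|_{H^m}\lesssim\varepsilon\langle t\rangle^{1/4}$. Also $Y_1:=u_0\circ X_0$ is $O(\varepsilon)$ in $L^1\cap\ell^1H^N$. Define
$$
M_1=\sup_{t\le T}\Big\{\langle t\rangle^{1/4}\|\nabla Y\|_{H^k}+\langle t\rangle^{3/4}\big(\|V\|_{k,t}+\|\nabla V_1\|_{k,J_t}\big)\Big\}.
$$
Split $Y=\mathbb PY+\mathbb QY$, where $\mathbb P$ is the Leray projection in $y$.

**The gradient part.** The divergence constraints give $\operatorname{div}(AV_i)=0$ for $i=1,2$. Thus
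$$\mathbb QV_i=\mathbb Q((I-A)V_i),\qquad \operatorname{div}V_1=\operatorname{tr}(\nabla V_1(I-A)).$$
Since $\det\nabla X=1$, $\operatorname{div}Y$ is a sum of quadratic and cubic terms in $\nabla Y$. By (2.4), (4.3) and Moser's inequality, $\mathbb QY$ contributes $O(\varepsilon M_1)$ to $M_1$.

**The solenoidal part: free evolution.** The pair $\mathbb PV$ solves (3.1) with $f=\mathbb P\operatorname{div}F$, and
$$
\mathbb PY(t)=Y^L(t)+\int_0^t\Gamma(t-\tau)\,\mathbb P\operatorname{div}F\,d\tau,\qquad Y^L=\Gamma\,\mathbb PY_1+(\Gamma'+|\xi|^2\Gamma)\,\mathbb PY_0 . \tag{5.4}
$$
We claim that
$$
\langle t\rangle^{1/4}\|\nabla Y^L\|_{H^k}+\langle t\rangle^{3/4}\|\mathbb U(t)\mathbb PV(0)\|_{k,t}\lesssim\varepsilon .
$$
This is clear for $t\le1$. For $t\ge1$ there are three contributions.

- For $Y_0$, use $|\xi_3|e^{-c_0t\mu}\lesssim t^{-1/2}\langle\xi\rangle e^{-c_0t\mu/2}$ and Lemma 2.2 at order $k+1$.
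- For $Y_1$ on $|\xi|\ge1$, use $t^{1/2}K+|\xi||\Gamma|\lesssim e^{-c_0t\mu}$ and Lemma 2.2.
- For $Y_1$ on $|\xi|\le1$, use $|\hat Y_1|\lesssim\varepsilon$ and (3.4).

**The solenoidal part: the source.** By (4.5), (2.4) and (4.3), $\|q\|_{k,t}\lesssim\varepsilon M_1\langle t\rangle^{-5/4}$. So $Z=(\nabla V_1,q)$ and $F$ satisfy
$$
\|Z\|_{k,J_t}\lesssim M_1\langle t\rangle^{-3/4},\qquad\|F\|_{k,J_t}\lesssim\varepsilon M_1\langle t\rangle^{-3/4}. \tag{5.5}
$$
Apply Moser's inequalities to (4.2) on each slab, and sum by Cauchy–Schwarz:
$$
\|F\|_{\ell^1H^k}\lesssim\|\nabla Y\|_{H^k}\|Z\|_{H^k},\qquad
\|F\|_{\ell^1H^m}\lesssim\|\nabla Y\|_{H^m}\|Z\|_{H^k}+\|\nabla Y\|_{H^k}\|Z\|_{H^m}.
$$
By (5.3) and (5.5), the $L^2(J_t)$ norms of these two quantities are $O(M_1^2\langle t\rangle^{-1})$ and $O(\varepsilon M_1\langle t\rangle^{-1/2})$. The integral of their geometric mean over $J_t$ is therefore $O(\varepsilon^{1/2}M_1^{3/2}\langle t\rangle^{-1/4})$. Dyadic summation and Lemma 2.2 give
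$$
\int_0^{t^-}\|e^{-ct\mu}F(\tau)\|_{k,t}\,d\tau\lesssim\varepsilon^{1/2}M_1^{3/2}\langle t\rangle^{-1/4}. \tag{5.6}
$$
Insert (5.5) and (5.6) into (3.5). Insert them also into (5.4), using $|\xi|^2|\widetilde\Gamma|\lesssim1$. We obtain
$$
\langle t\rangle^{\frac14}\|\nabla(\mathbb PY-Y^L)\|_{H^k}+\langle t\rangle^{\frac34}\|\mathbb PV-\mathbb U(t)\mathbb PV(0)\|_{k,t}\lesssim\varepsilon M_1+\varepsilon^{1/2}M_1^{3/2}.
$$
The remaining term $\|\nabla\mathbb PV_1\|_{k,J_t}$ is then controlled by (3.6).

**Conclusion.** We have shown $M_1\lesssim\varepsilon+\varepsilon M_1+\varepsilon^{1/2}M_1^{3/2}$. By continuity in $T$, $M_1\lesssim\varepsilon$. Now (4.4) and Lemma 5.1 give (1.2) with $a=\frac34$. The argument also gives
$$
\|V(t)-\mathbb U(t)\mathbb PV(0)\|_{k,t}\lesssim\varepsilon^2\langle t\rangle^{-3/4}. \tag{5.7}
$$

## 6. The lower bounds in Theorem 2

Constants in this section may depend on the data. For a Schwartz vector field $\psi$, put
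$$
\mathcal I(t,s)=\langle t\rangle^{a+\frac14}\int\mathcal R_tV_2(s)\cdot\psi\,dy=-\langle t\rangle^{a-\frac14}\int\mathcal R_tY(s)\cdot\partial_3\psi\,dy .
$$
It suffices to find $\psi$ with
$$
\liminf_{t\to\infty}|\mathcal I(t,t)|>0. \tag{6.1}
$$
Indeed, since $V_2=b\circ X$ and $X$ preserves volume, Hölder's inequality turns (6.1) into the two bounds on $b$ in (1.3). The bound on $\nabla u$ then follows from $\|v(t)\|_{L^2}^2=2\int_t^\infty\|\nabla u\|_{L^2}^2\,d\tau$.

For the last bound, (1.2) gives $|\mathcal I(t,nt)|\le Cn^{-a-1/4}$ for $t,n\ge1$. Fix $n$ large. Then for all large $t$,
$$
0<c\le|\mathcal I(t,t)-\mathcal I(t,nt)|\le Ct^{a-\frac14}\int_t^{nt}\|u\|_{L^\infty}\,d\tau . \tag{6.2}
$$
This excludes $\|u\|_{L^\infty}=o(t^{-a-3/4})$.

**Case (a).** Since $0\ne\mathcal S\in L^2(\mathbb R^2)$, we have $\partial_1\mathcal S\neq0$. Choose $\psi_0\in C_c^\infty(\mathbb R^2;\mathbb R^3)$ with $\int\mathcal S\cdot\partial_1\psi_0=1$. Choose $\zeta\in C_c^\infty(\mathbb R)$ with $\zeta(0)=1$, and take
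$$\psi=\partial_1\psi_0(y_h)\,\zeta(y_3/L).$$
By dominated convergence, $\mathcal I(t,0)\to1$. Integrating by parts in $y_1$ and using (5.3),
$$
|\mathcal I(t,t)-\mathcal I(t,0)|\le CL^{-1/2}\langle t\rangle^{-1/4}\|\nabla(Y(t)-Y_0)\|_{L^2}\le CL^{-1/2},
$$
with $C$ independent of $L$. So (6.1) holds for large $L$.

The same integration by parts bounds the difference in (6.2) by $C\int_t^{nt}\|\nabla u\|_{L^\infty}d\tau$. Hence $\int_0^\infty\|\nabla u\|_{L^\infty}dt=\infty$.

**Case (b).** Here $Y_0=0$ and $Y_1=\delta\varphi$. By (5.7),
$$
\big\|\langle t\rangle\mathcal R_tV_2(t)-\delta\,\langle t\rangle\mathcal R_t\partial_3\Gamma(t)\varphi\big\|_{L^2}\le C_\varphi\delta^2 .
$$
The Fourier transform of $\langle t\rangle\mathcal R_t\partial_3\Gamma(t)\varphi$ is $i\xi_3\,(\Gamma\hat\varphi)(t,\xi_h,\langle t\rangle^{-1/2}\xi_3)$. As $t\to\infty$, it converges locally uniformly on $\{\xi_h\ne0\}$ to
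$$
i\xi_3|\xi_h|^{-2}e^{-\xi_3^2/|\xi_h|^2}\hat\varphi(\xi_h,0)\not\equiv0 .
$$
Choose $\psi$ with $\hat\psi\in C_c^\infty(\{\xi_h\ne0\})$ and nonzero pairing with this limit. Then $\liminf|\mathcal I(t,t)|\ge c_\varphi\delta-C_\varphi\delta^2$, which is positive for small $\delta$. This completes the proof of Theorem 2. ∎

## 7. Proof of Theorem 3

Suppose the theorem fails for some $p,\eta,R$. Then every datum $(0,b_0)$ with $b_0\in C_c^\infty$ and $\|b_0\|_{\ell^pH^N}<\eta$ has a global smooth solution satisfying $\sup_t\|v\|_{H^N}\le R$.

### Step 1: a long twisted tube

Let $\Lambda$ be large. Choose $\Omega\in C_c^\infty((0,\infty))$ with $\Omega'(1)=\Lambda$, and $\chi\in C_c^\infty((0,1))$ with $\int\chi=1$. Set
$$
b_0=L^{-1}\chi(x_3/L)\,\Omega(|x_h|)\,(-x_2,x_1,0). \tag{7.1}
$$
This field is divergence free, and $\|b_0\|_{\ell^pH^N}\le C_{\Omega,\chi,N}L^{1/p-1}$. By (1.4) and interpolation, $\|b(t)\|_{L^\infty}\le C\|b_0\|_{L^2}^{1/2}R^{1/2}$. Since $p>1$, we can fix $L$ so large that
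$$
\|b_0\|_{\ell^pH^N}<\eta/2,\qquad \sup_t\|b(t)\|_{L^\infty}\le1/2 .
$$
Between $x_3=0$ and $x_3=L$, the field lines of $B_0$ rotate through the angle $\Omega(|x_h|)$.

### Step 2: the field relaxes

We claim that $\|\nabla b(t)\|_{L^\infty}\to0$.

Take any $t_n\to\infty$ and $x_n\in\mathbb R^3$. On the time interval $[0,1]$, the functions $v(t_n+\cdot,x_n+\cdot)$ and their pressures are bounded in $H^3$. The time derivatives of these functions are bounded in $H^1$. So a subsequence converges in $C([0,1];C^1_{\rm loc})$.

By (1.4), the limiting velocity has zero gradient. It lies in $L^2$, so it vanishes. The limiting field $B_\infty=e_3+b_\infty$ is therefore independent of time, and
$$
B_\infty\cdot\nabla B_\infty=\nabla P_\infty,\qquad b_\infty,P_\infty\in H^3,\qquad|b_\infty|\le\tfrac12 .
$$

If $f\in H^1$ and $B_\infty\cdot\nabla f=0$, then $f=0$. Indeed, $f^2B_\infty$ is integrable and divergence free, so its integral vanishes, while its third component is at least $f^2/2$.

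Apply this to $f=\frac12(|B_\infty|^2-1)-P_\infty$. It follows that $(\operatorname{curl}B_\infty)\times B_\infty=0$. Hence $\operatorname{curl}B_\infty=\gamma B_\infty$ with $\gamma\in H^1$. Taking the divergence gives $B_\infty\cdot\nabla\gamma=0$, so $\gamma=0$.

Thus $b_\infty$ is curl free, divergence free and square integrable, so $b_\infty=0$. Since $t_n$ and $x_n$ were arbitrary, the claim follows.

### Step 3: relaxation forces a large deformation

Let $\Psi_t$ be the flow of $u$, with $\Psi_0=\mathrm{id}$. Let $\Phi^t$ be the time-$L$ map of the autonomous vector field $B(t,\cdot)$. Since $\nabla\Psi_t\,B_0=B(t)\circ\Psi_t$, we have
$$
\Phi^t\circ\Psi_t=\Psi_t\circ\Phi^0 . \tag{7.2}
$$
By Step 2, we can fix $T$ with $|(\nabla\Phi^T)^{-1}|\le e^{L\|\nabla b(T)\|_{L^\infty}}\le2$ everywhere.

The matrix $(\nabla\Psi_T(y))^{-\top}$ maps the plane $B_0(y)^\perp$ onto $B(T,\Psi_T(y))^\perp$. Call this restriction $\Pi(y)$, and let $\Theta=\sup_y|\Pi(y)|<\infty$.

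For a matrix $\mathsf M$ of determinant one, $\mathsf M^{-\top}\xi\times\mathsf M^{-\top}\xi'=\mathsf M(\xi\times\xi')$. So $\Pi(y)$ multiplies areas by $|B(T,\Psi_T(y))|/|B_0(y)|\ge1/3$. Hence $|\Pi(y)^{-1}|\le3\Theta$.

Differentiating (7.2) gives
$$
(\nabla\Phi^0(y))^{-\top}\big|_{B_0(y)^\perp}=\Pi(\Phi^0(y))^{-1}\,\big(\nabla\Phi^T(\Psi_T(y))\big)^{-\top}\,\Pi(y).
$$
At $y=(1,0,0)$ the plane $B_0(y)^\perp$ is horizontal. In polar frames, the horizontal part of $\nabla\Phi^0(y)$ is $\left(\begin{smallmatrix}1&0\\ \Lambda&1\end{smallmatrix}\right)$. The left side therefore has norm at least $\Lambda$, and so
$$
\Lambda\le6\Theta^2 . \tag{7.3}
$$

### Step 4: an undamped wave packet

Choose a point $y^*$ and a unit vector $\xi^*\perp B_0(y^*)$ with $|\Pi(y^*)\xi^*|\ge\Theta/2$. By the flow-box theorem, there is a smooth function $\theta$ near $y^*$ with $B_0\cdot\nabla\theta=0$ and $\nabla\theta(y^*)=\xi^*$. On a small ball about $y^*$, of radius less than $1/2$,
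$$
\tfrac12\le|\nabla\theta|\le2,\qquad|(\nabla\Psi_T)^{-\top}\nabla\theta|\ge\Theta/3 .
$$
Take a smooth function $\rho$ compactly supported in this ball, with $\|\rho\|_{L^2}=c_N\eta$. For large $\lambda$, set
$$
g_0=\lambda^{-N-1}\operatorname{curl}\Big(\sin(\lambda\theta)\,\rho\,\frac{B_0\times\nabla\theta}{|\nabla\theta|^2}\Big)=\lambda^{-N}\cos(\lambda\theta)\,\rho B_0+\lambda^{-N-1}\sin(\lambda\theta)\,d_0,
$$
where $d_0\in C_c^\infty$ does not depend on $\lambda$.

We have $\limsup_{\lambda\to\infty}\|g_0\|_{\ell^pH^N}\le C_N\|\rho\|_{L^2}$. Choose $c_N$ so that this is less than $\eta/2$. For large $\lambda$, the solution $v'=(u',b')$ with data $(0,b_0+g_0)$ is then global and bounded by $R$ in $H^N$.

Define $g(t)$ by $g(t)\circ\Psi_t=\nabla\Psi_t\,g_0$. With $\theta_t=\theta\circ\Psi_t^{-1}$ and $\rho_t=\rho\circ\Psi_t^{-1}$,
$$
g=\lambda^{-N}\cos(\lambda\theta_t)\,\rho_tB+\lambda^{-N-1}\sin(\lambda\theta_t)\,d_t,\qquad B\cdot\nabla\theta_t=0,\qquad \operatorname{div}g=0,
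$$
where $d_t$ is smooth, compactly supported and independent of $\lambda$.

Below, $O(\cdot)$ refers to $\lambda\to\infty$, uniformly on $[0,T]$, with everything else fixed. If $f\in C_c^\infty$ and $\nabla\vartheta\ne0$ on its support, then for each integer $r\ge1$,
$$
\|e^{i\lambda\vartheta}f\|_{H^{-r}}\le C_r\lambda^{-r}\big\||\nabla\vartheta|^{-r}f\big\|_{L^2}+O(\lambda^{-r-1}). \tag{7.4}
$$
To see this, pair with a test function and integrate by parts $r$ times. Every term with fewer than $r$ derivatives on the test function can be integrated by parts once more.

The pair $(u,b+g)$ solves the induction equation exactly. It solves the momentum equation up to the error
$$
e=B\cdot\nabla g+g\cdot\nabla B+\operatorname{div}(g\otimes g).
$$
Because $B\cdot\nabla\theta_t=0$, the first two terms are oscillatory with amplitude $O(\lambda^{-N})$. Also $\|g\otimes g\|_{L^2}=O(\lambda^{-2N})$. By (7.4), $\|e\|_{H^{-1}}=O(\lambda^{-N-1})$.

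Let $(\dot u,\dot b)=v'-(u,b+g)$ and $B'=e_3+b'$. Then
$$
\begin{aligned}
\partial_t\dot u+u'\cdot\nabla\dot u-\Delta\dot u+\nabla\dot P&=B'\cdot\nabla\dot b-\dot u\cdot\nabla u+\dot b\cdot\nabla(b+g)+e,\\
\partial_t\dot b+u'\cdot\nabla\dot b&=B'\cdot\nabla\dot u-\dot u\cdot\nabla(b+g)+\dot b\cdot\nabla u,
\end{aligned}
$$
with zero initial data. The Lipschitz norm of $(u,b+g)$ is $O(1)$. The $L^2$ energy estimate, with the viscosity used to handle $e$, and Gronwall's inequality give
$$
\|b'(T)-b(T)-g(T)\|_{L^2}=O(\lambda^{-N-1}).
$$
Pairing with $g(T)$, we obtain
$$
\|g(T)\|_{L^2}^2+O(\lambda^{-2N-1})=\int(b'(T)-b(T))\cdot g(T)\,dx\le2R\,\|g(T)\|_{H^{-N}} .
$$

Multiply by $\lambda^{2N}$ and let $\lambda\to\infty$. The left side tends to $\frac12\|\rho_TB(T)\|_{L^2}^2\ge\frac18\|\rho\|_{L^2}^2$. On the support of $\rho_T$ we have $|\nabla\theta_T|\ge\Theta/3$. By (7.4), the upper limit of the right side is therefore at most $C_NR\,\Theta^{-N}\|\rho\|_{L^2}$. Hence
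$$
\Theta^N\le C_NR/\eta ,
$$
where $C_N$ does not depend on $\Lambda$. For large $\Lambda$ this contradicts (7.3), which proves Theorem 3. ∎

## References

[AZ] H. Abidi, P. Zhang, *On the global solution of a 3-D MHD system with initial data near equilibrium*, Comm. Pure Appl. Math. 70 (2017); arXiv:1511.02978.

[BL] J. Bourgain, D. Li, *Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces*, Invent. Math. 201 (2015).

[CHZ] Y. Cai, B. Han, N. Zhao, *On the energy method for the global solutions to the three dimensional incompressible non-resistive MHD near equilibrium*, arXiv:2310.09732.

[CNY] Q. Chen, Y. Nie, W. Ye, *Sharp ill-posedness for the non-resistive MHD equations in Sobolev spaces*, J. Funct. Anal. 286 (2024).

[DKZ] M. Dolce, N. Knobel, C. Zillinger, *Large norm inflation of the current in the viscous, nonresistive magnetohydrodynamics equations*, SIAM J. Math. Anal.

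[DPZ] S. Ding, R. Pan, Y. Zhu, *Global well-posedness of 2D incompressible MHD equations without magnetic diffusion*, arXiv:2505.15532.

[DZ] W. Deng, P. Zhang, *Large time behavior of solutions to 3-D MHD system with initial data near equilibrium*, Arch. Ration. Mech. Anal. 230 (2018); arXiv:1702.05260.

[FMRR] C. Fefferman, D. McCormick, J. Robinson, J. Rodrigo, *Higher order commutator estimates and local existence for the non-resistive MHD equations and related models*, J. Funct. Anal. 267 (2014).

[FV] S. Friedlander, M. Vishik, *Instability criteria for the flow of an inviscid incompressible fluid*, Phys. Rev. Lett. 66 (1991).

[LXZ] F. Lin, L. Xu, P. Zhang, *Global small solutions of 2-D incompressible MHD system*, J. Differential Equations 259 (2015); arXiv:1302.5877.

[Mo] H. K. Moffatt, *Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. Part 1*, J. Fluid Mech. 159 (1985).

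[XZ] L. Xu, P. Zhang, *Global small solutions to three-dimensional incompressible magnetohydrodynamical system*, SIAM J. Math. Anal. 47 (2015); arXiv:1304.2869.
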